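\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\fol}{{\mathcal F}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\calm}{{\mathcal M}}
\newcommand{\calp}{{\mathcal P}}
\newcommand{\dF}{d_{\mathcal F}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qed}{\hfill $\Box$\medskip}
\newcommand{\pf}{\noindent {\it Proof}. }

\begin{document}

\title{Herman rings and the uniqueness of closed currents invariant by holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A holomorphic foliation on a projective surface is known to carry an invariant closed positive current for one of two reasons: it has an algebraic leaf, or it has an invariant transverse metric. One expects that there is no third reason. Touzet \cite{touzet} proved this for foliations without singularities, in line with a conjecture of Ghys \cite{ghys}. For singular foliations, Rebelo \cite{rebelo} obtains an algebraic leaf when a minimal set in the support of the current contains a contracting trajectory of infinite length.

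The problem is open even when all the singular points are hyperbolic. In that case Touzet \cite{touzet} rules out diffuse currents if the normal bundle has non-negative self-intersection. Dinh, Nguyen and Sibony \cite{dns} prove that there is a unique directed harmonic current, provided that there is no closed one. If a diffuse closed current exists, their theorem determines the cohomology class of the diffuse harmonic currents, but not the currents themselves.

In this paper we prove the expected alternative for foliations with more than one diffuse current supported off the singular set. The heart of the matter is to exclude the analogue of the Herman rings of rational maps. A {\it Herman ring} of a foliation $\fol$ is a connected open set $V$ on which $\fol$ is defined by a closed holomorphic $1$-form $s$ without zeros, such that $\re s=d\rho$ for a proper function $\rho:V\to(-1,1)$. Thus $V$ is filled by compact Levi-flat hypersurfaces, each carrying an invariant current. The question is whether this picture can stop at some fractal boundary, beyond which the dynamics is arbitrary.

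\medskip

\noindent {\bf Theorem A} (Main Theorem): {\sl Let $\fol$ be a holomorphic foliation, with arbitrary singularities, on a projective surface $X$. If $\fol$ has a Herman ring, then one of the following holds.
\begin{itemize}
\item[{\rm (i)}] $\fol$ leaves invariant a nonzero effective divisor of self-intersection zero.
\item[{\rm (ii)}] There is a generically finite map $\pi:X'\to X$, with $X'$ a smooth projective surface, such that $\pi^*\fol$ is defined by a global holomorphic $1$-form.
\end{itemize}}

\noindent {\bf Theorem B}: {\sl Suppose that a foliation on a projective surface has two non-proportional diffuse invariant closed positive currents whose supports avoid its singular set. Then {\rm (i)} or {\rm (ii)} holds.}

\medskip

The condition on the supports is automatic when the singular points are hyperbolic or saddle-nodes \cite[Lemmas 4.2 and 4.3]{rebelo}. On projective surfaces, we can therefore weaken the hypothesis on closed currents in the unique ergodicity theorem to a hypothesis on algebraic curves.

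\medskip

\noindent {\bf Corollary C}: {\sl Let $\fol$ be a foliation on a projective surface whose singular set is non-empty and consists of hyperbolic points. If $\fol$ has no invariant algebraic curve, then it has exactly one directed positive $dd^c$-closed current of mass one.}

\medskip

These results fall short of the full conjecture. We do not exclude a foliation with a single diffuse invariant current, and Theorem~B does not cover currents passing through singular points.

No arithmetic condition is imposed on the periods of $s$. The difficulty in Theorem~A is that a Herman ring is pseudoflat, so no theorem of Hartogs type extends $s$. By contrast, the complement of an analytic Levi-flat hypersurface without invariant measure is a modification of a Stein space \cite{canales}. Rings for a foliation defined only locally exist in projective $K3$ surfaces \cite{ku}. The related extension problem for a compact leaf with linearizable holonomy is posed in \cite{clpt}; it falls under alternative (i) and is not treated here. When the foliation is not of general type one can turn to the birational classification \cite{brunella}, but our argument does not use it.

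The method is as follows. We cut $X$ along the ring and use $s$ to reglue a rank two bundle with a connection along the leaves. This resembles the twist flows of Goldman \cite{goldman}. If $s$ extends to neither side, we get a bounded entire curve in a finite-dimensional space of second order equations along the leaves. We then study this space near infinity. There the equations degenerate to Higgs fields, as in Simpson's compactification \cite{simpson}, and a WKB analysis produces many holomorphic functions. They extend inwards as pluriharmonic functions, and this is incompatible with the entire curve. The last step follows ideas of Grauert--Riemenschneider \cite{gr} and Napier--Ramachandran \cite{nr}.

Section~2 collects what the Hodge index theorem says about a Herman ring. Section~3 constructs the space of equations and the entire curve. Sections~4 and~5 describe this space near infinity. Section~6 obtains a Herman ring from two currents. The theorems are proved in Section~7, which ends with examples.

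\section{Preliminaries}

\subsection{Connections and currents}

Let $\fol$ be a foliation with isolated singularities on a smooth projective surface $X$. We write $K_\fol$ for its cotangent bundle, $N$ for its normal bundle and $\dF$ for the differential along the leaves. A {\it connection} on a vector bundle $E$ will mean a holomorphic operator $\nabla:E\to E\otimes K_\fol$ satisfying the Leibniz rule for $\dF$. Sections killed by $\nabla$, and subbundles preserved by it, are {\it horizontal}. The conormal bundle has Bott's connection $\nabla\omega=d\omega\in K_X=N^*\otimes K_\fol$, and $N$ has the dual one.

An {\it invariant current} is a closed positive $(1,1)$-current directed by $\fol$. Off the singular set it is given by a transverse invariant measure, and it is {\it diffuse} if this measure has no atoms. If its support avoids the singular set, it can be integrated against leafwise $2$-forms, and it annihilates the $\dF$-exact ones.

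We use the Hodge index theorem in the following form. If $a\neq0$ is a real $(1,1)$-class with $a^2=0$, then the intersection form on $a^\perp$ is negative semidefinite with kernel $\R a$.

\subsection{Herman rings}

From here to the end of Section~5 we assume that {\it $\fol$ has a Herman ring $(V,s,\rho)$ and satisfies neither {\rm (i)} nor {\rm (ii)}}. Put $V_r=\{|\rho|<r\}$ and $S=\{\rho=0\}$, and let $i\Lambda\subset i\R$ be the group of periods of $s$.

Choose smooth vector fields on which $s$ takes the values $1$ and $i$. Their flows send leaves to leaves, and the first one identifies $V$ with $S\times(-1,1)$. Pushing a path $c\subset V$ by these flows, we see that
\begin{equation}\label{sameleaf}
\text{the ends of $c$ lie on the same leaf if and only if }\int_cs\in i\Lambda .
\end{equation}
If $\Lambda$ were discrete, the leaves in $V$ would be compact and (i) would hold. So every leaf in $V$ is dense in its level of $\rho$. Consequently, meromorphic first integrals on $V$ are constant. By the maximum principle, a pluriharmonic function defined near a level is constant on that level.

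No algebraic curve $\Delta$ contains a plaque of $V$. Hence each point of $V$ is the center of a flow box $\D\times\D$, with plaques $\D\times\{z\}$, such that $\partial\D\times\overline\D$ misses $\Delta$. We call such a box {\it adapted} to $\Delta$. Let $\Delta^\epsilon$ be the closed $\epsilon$-neighborhood of $\Delta$. By compactness, for small $\epsilon$,
\begin{equation}\label{thin}
\begin{array}{l}\text{if $L\subset\overline{V_{3/4}}$ is a leaf, each component of $L\cap\Delta^\epsilon$}\\ \text{is a compact subset of a plaque.}\end{array}
\end{equation}

Let $\kappa$ be a smooth nondecreasing function equal to $0$ near $-1$ and to $1$ near $1$. The form
$$
T=d\kappa(\rho)\wedge\im s
$$
is an invariant current. Its class is nonzero, has square zero and does not depend on $\kappa$. An irreducible curve meets $V$ if and only if it has positive intersection with $T$, and then it meets every level. We choose $\kappa$ so that $T$ is supported in $V_{1/4}$.

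\begin{lema}\label{sides}
{\rm (a)} The set $X\setminus S$ has two components. Let $X^+$ and $X^-$ be their unions with $V$.

{\rm (b)} The form $s$ extends meromorphically neither to $X^+$ nor to $X^-$.

{\rm (c)} The curves disjoint from $V$ are finite in number, and their union $\Gamma$ satisfies $H^1(X\setminus\Gamma,\Z)=H^1(X,\Z)$.
\end{lema}

\pf (a) Otherwise $d\kappa(\rho)$ extends by zero to a closed form which is not exact. It is cohomologous to $\re\eta$ for some holomorphic $1$-form $\eta\ne0$. Then
$$
\int\re\eta\wedge\im\eta\wedge T=\int d\kappa(\rho)\wedge\im\eta\wedge T=0 .
$$
So $\eta$ vanishes on an open set of leaves and defines $\fol$, which is (ii).

(b) Finitely many curves disjoint from $V$ have a negative semidefinite intersection matrix. If it is not definite, it has a nonzero integral null vector $D_+-D_-$, with $D_\pm$ effective and without common component. Then $D_+^2=D_-^2=0$, so the curves support a nonzero effective divisor of square zero.

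Suppose that $s$ extends to $X^+$. Its polar curve $C$ is compact and invariant. On $X\setminus C$ we have $iT=d(\kappa(\rho)s)$, where $\kappa(\rho)$ is extended by $0$ and $1$. So the class of $T$ is a combination of the components of $C$. These are therefore not negative definite, and (i) holds. The other side is treated in the same way.

(c) Suppose that an effective divisor $D\neq0$ disjoint from $V$ has square zero. Then $D-cT=dd^cu$ for some $c>0$. On $V$, the function $u$ differs from a function of $\rho$ by a pluriharmonic function, so it is a function of $\rho$. It is concave, not affine, and affine near each end. Its slope is thus nonzero at one end, and there $\partial u$ extends a multiple of $s$ meromorphically to the corresponding side. This contradicts (b).

So every finite set of curves disjoint from $V$ is negative definite, and their classes are linearly independent. The statement follows from the Gysin sequence.\qed

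By a {\it cover} of $X$ we mean a resolution of the normalization of $X$ in a finite extension of $\C(X)$ which is unramified over $V$. Each component of the preimage of $V$ is a Herman ring. The pulled-back foliation does not satisfy (ii). It does not satisfy (i) either: an invariant divisor as in (i) would be proportional to the pull-back of $T$, and its image would be proportional to $T$.

\begin{lema}\label{cover}
After replacing $X$ by a cover, we may assume that no cover of degree two is trivial over $V$.
\end{lema}

\pf We first show that in any cover the preimage of $S$ has at most two components. We may assume that the cover is Galois. Form the graph whose edges are these components and whose vertices are the components of their complement. By Lemma~\ref{sides}(a) it is a tree.

Suppose that a vertex $U$ has three edges $S_1,S_2,S_3$. The corresponding forms $T_j$ are mutually orthogonal, so after scaling we have $T_1-T_2=dd^cu$. The function $u$ is constant on $S_3$ and pluriharmonic on the side of $S_3$ opposite to $U$. It is therefore constant on that side, and by continuation on the part of $U$ outside the supports of $T_1$ and $T_2$. Likewise it is constant on the far side of the support of $T_1$. But on the first ring $u$ is a convex, non-affine function of $\rho$, so it cannot be constant near both ends.

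Thus the tree is a path. The Galois group is transitive on its edges, so there are at most two.

Now let $X_1\to X$ be a double cover trivial over $V$, and let $X_2\to X_1$ be a double cover trivial over one of the two lifts of $V$. The classes of the two lifts are proportional, so the branch curve also misses the other lift. Then $X_2$ is a cover of $X$ in which $S$ has at least three preimages, which is impossible.\qed

We assume from now on that this replacement has been made.

\section{Linear equations along the leaves}

Fix a nonzero rational vector field $\delta$ tangent to $\fol$ and a nonzero rational section $\omega$ of $N^*$. Write $\nabla_\delta\omega=g\omega$. A {\it differential module} is a finite-dimensional $\C(X)$-vector space on which $\delta$ acts according to the Leibniz rule. The rational sections of a bundle with connection form such a module.

\subsection{Regluing along the ring}

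On $V$ the bundle $\calo\oplus N^*$ has the horizontal frame $(1,s)$. For $w\in\C$, glue its restrictions to $X^+$ and $X^-$ by the matrix
$$
A_w=\begin{pmatrix}w&w-1\\1&1\end{pmatrix}\in SL_2(\C),
$$
written in this frame. We get a holomorphic family of bundles with connection $E_w$ on $X$, with $\det E_w=N^*$. They are algebraic by GAGA. Let $\calm_w$ be the differential module of $E_w$.

\begin{lema}\label{simple}
For $w\neq0,1$ the modules $\calm_w$ are simple and pairwise non-isomorphic.
\end{lema}

\pf A submodule of rank one gives a horizontal meromorphic line in $\calo\oplus N^*$ over each side. On $V$ its slope in the frame $(1,s)$ is a first integral, hence a constant. By Lemma~\ref{sides}(b) the slope is $0$ or $\infty$. But no entry of $A_w$ vanishes, so $A_w$ does not send an axis to an axis.

For the same reason, an isomorphism $\calm_w\to\calm_{w'}$ is given on each side by a constant diagonal matrix. Multiplying on the left and on the right by such matrices does not change the quotient of the product of the diagonal entries by the determinant. Hence $w=w'$.\qed

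Let $H_0$ be an ample divisor. The sets $\{w:H^0(E_w(mH_0))\neq0\}$ are closed analytic and cover $\C$, so one of them is $\C$. Fix an effective divisor $H$ with $H^0(E_w(H))\ne0$ for all $w$. By Grauert's direct image theorem there are sections $\sigma_w\in H^0(E_w(H))$, holomorphic in $w$ and nonzero for $w$ outside a discrete set.

\subsection{The space of equations}

Let $E$ be a rank two bundle with connection and determinant $N^*$. View $\sigma\in H^0(E(H))$ as a rational section of $E$, and write
$$
\sigma\wedge\delta\sigma=P\omega,\qquad\delta\sigma\wedge\delta^2\sigma=Q\omega .
$$
Then $P$ and $Q$ lie in $\W=H^0(X,\calo(B))$, for an effective divisor $B$ depending only on $H$, $\delta$ and $\omega$. If $P\neq0$, then
\begin{equation}\label{equation}
\delta^2\sigma=b\,\delta\sigma+c\,\sigma,\qquad b=\frac{\delta P}{P}+g,\quad c=-\frac QP .
\end{equation}

Let $\Omega\subset{\mathbb P}(\W\oplus\W)$ be the set of points $e=[P:Q]$ with $P\neq0$. Fix a norm on $\W$ and put
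$$
\tau(e)=\big(\|Q\|/\|P\|\big)^{1/2}.
$$
The sets $\{\tau\le R\}$ are compact. For $e\in\Omega$, equation (\ref{equation}) defines a differential module $\calm_e$ with basis $\sigma,\delta\sigma$. We identify its determinant with the module of $N^*$ by $\sigma\wedge\delta\sigma=P\omega$.

Cover $X$ by finitely many affine sets, each carrying a generator $v$ of the tangent sheaf of $\fol$ and an equation $h$ of $H$. Call $e$ {\it regular} if all the expressions
\begin{equation}\label{wronskians}
v^i(h\sigma)\wedge v^j(h\sigma),\qquad i,j\ge0,
\end{equation}
are holomorphic sections of $N^*$. These are divisibility conditions, so the regular points form a Zariski closed subset of $\Omega$. On this subset the expressions (\ref{wronskians}) are continuous rational functions of $(P,Q)$, homogeneous of degree one.

Let $e$ be regular. By Cramer's rule the sections $v^i(h\sigma)$ generate a coherent sheaf, which is stable under $v$. Its double dual is a bundle with connection $E_e$, and $\sigma\in H^0(E_e(H))$. A {\it solution} of $e$ on a plaque is a function $u=\phi(\sigma)$, where $\phi$ is a horizontal section of $E_e^*$ along the plaque. It satisfies $\delta^2u=b\,\delta u+cu$, and $hu$ is holomorphic. On plaques of $V$ the function $u$ determines $\phi$.

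Let $\Omega_0$ be the set of regular $e$ such that $E_e$ has trivial monodromy along every leaf in $\overline{V_{3/4}}$. This is a closed analytic subset of $\Omega$. Indeed, given a regular point $e_0$, there is a curve $\Delta$ such that the coefficients of the equation are holomorphic off $\Delta^\epsilon$ for all $e$ in a neighborhood of $e_0$. By (\ref{thin}), every loop in a leaf is homotopic to one avoiding $\Delta^\epsilon$. Along such a loop the monodromy is holomorphic in $e$ on that neighborhood.

The sections $\sigma_w$ give a holomorphic map
$$
f:\C\to{\mathbb P}(\W\oplus\W).
$$
By Lemma~\ref{simple}, for $w$ outside a discrete set we have $P\neq0$ and $\calm_{f(w)}\simeq\calm_w$. Since $E_w$ has a horizontal frame on $V$, for these $w$ we also have:
\begin{equation}\label{bounded}
\begin{array}{l}\text{$f(w)\in\Omega_0$, and along each leaf in $V$ the solutions of $f(w)$}\\ \text{are bounded as sections of $\calo(H)$.}\end{array}
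\end{equation}

\section{The equations near infinity}

Let $e\in\Omega_0$, and let $\ell\subset E_e^*$ be a horizontal holomorphic line subbundle over $V_{1/2}$. The restriction of $\sigma$ to $\ell$ vanishes along an effective divisor $D$ of $V_{1/2}$, so that $\ell\simeq\calo(H-D)$. If $\phi$ is a local horizontal frame of $\ell$ and $u=\phi(\sigma)$, then $hu$ is a local equation of $D$. The form
$$
\alpha=\dF u/u
$$
does not depend on $\phi$, and is a meromorphic section of $K_\fol$ over $V_{1/2}$. The bundle $\ell$ has transition functions constant along the leaves, so its curvature integrates to zero against $T$. Hence
\begin{equation}\label{degree}
\int_DT=H\cdot T .
\end{equation}

We give divisors the topology of currents. It is metrizable, and convergence amounts to the uniform convergence of suitable local equations.

\begin{prop}\label{wkb}
There is a constant $d_0$ with the following property. Let $e_n\in\Omega_0$ satisfy $\tau_n=\tau(e_n)\to\infty$. After passing to a subsequence, there are a nonzero section $\gamma\in H^0(X,K_\fol)$ and an algebraic curve $\Delta$ such that:
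\begin{enumerate}
\item For large $n$, the equation $e_n$ has a solution which is unbounded along a leaf in $V$, as a section of $\calo(H)$.
\item For large $n$, the bundle $E_{e_n}^*$ has exactly two horizontal line subbundles $\ell_n^\pm$ over $V_{1/2}$. The same is true for $e\in\Omega_0$ near $e_n$, and the corresponding local functions $hu$ can be chosen holomorphic in $e$.
\item The forms $\alpha_n^\pm/\tau_n$ tend to $\pm\gamma$, uniformly on compact subsets of $V_{1/2}\setminus\Delta$.
\item The divisors $D_n^\pm$ tend to the restrictions of effective divisors of $X$ of degree at most $d_0$.
\end{enumerate}
\end{prop}

\pf {\it Step 1: the limit quadratic differential.} Normalize $\|P_n\|=1$. We may assume that $P_n\to P\ne0$ and $Q_n/\tau_n^2\to Q\neq0$. Let $\Delta$ be a curve containing $H$, $B$, the singular set of $\fol$, the zeros of $P$ and $Q$, and the zeros and poles of $\delta$ and $\omega$. Its degree can be bounded independently of the sequence. On compact subsets of $X\setminus\Delta$, the functions $b_n$ are bounded and $c_n/\tau_n^2$ tends to $q=-Q/P$.

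Let ${\bf q}$ be the rational section of $K_\fol^2$ with ${\bf q}(\delta)=q$. Differentiating (\ref{equation}) repeatedly shows that, off $\Delta$,
$$
\tau_n^{-2j}\;h\sigma\wedge v^{2j+1}(h\sigma)\longrightarrow{\bf q}(v)^j\,\frac v\delta\,h^2P\omega .
$$
The left side is holomorphic by regularity, so the limit is holomorphic across $\Delta$. Since this holds for all $j$, the section ${\bf q}$ is holomorphic.

\medskip

\noindent {\it Step 2: paths.} Let $K$ be a compact subset of $\overline{V_{2/3}}\setminus\Delta$. We claim that there is a compact set $K'\subset V\setminus\Delta$ with the following property. For every $x\in K$ and each branch of $\sqrt{\bf q}$ at $x$, there is a piecewise smooth leafwise path $p:[0,\infty)\to K'$ starting at $x$, along which the continued branch satisfies
\begin{equation}\label{monotone}
|\sqrt{\bf q}(\dot p)|=1,\qquad|\arg\sqrt{\bf q}(\dot p)|<\pi/4 .
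\end{equation}

Choose $\epsilon$ as in (\ref{thin}). Enlarge $K$ so that it contains $\overline{V_{2/3}}\setminus\Delta^\epsilon$. In the leaf of $x$, consider the straight rays from $x$ for the flat metric $|{\bf q}|$, with directions as in (\ref{monotone}). By (\ref{thin}), a path of finite $|{\bf q}|$-length stays in a compact part of the leaf. So all but countably many rays avoid $\Delta$ and have infinite length.

Such a ray cannot stay in $\Delta^\epsilon$ from some time on. It would then stay in a compact part of a plaque, whereas straight segments of a holomorphic quadratic differential on a disc minimize length \cite{strebel}. So the ray has an initial segment of length at least one which ends outside $\Delta^\epsilon$. The segments with the same length and direction issued from points near $x$ have the same properties. Finitely many such families cover $K$, with both choices of branch. Concatenating their members proves the claim.

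\medskip

\noindent {\it Step 3: decaying solutions.} Along a path $p$ as above, put
$$
U_\pm=\sqrt q\,u\pm\delta u/\tau_n .
$$
The equation $e_n$ becomes
$$
\dot U_\pm=\pm\tau_n\sqrt{\bf q}(\dot p)\,U_\pm+o(\tau_n)\,(|U_+|+|U_-|),
$$
uniformly on $K'$. For any $\eta>0$ and large $n$, the cone $|U_-|\le\eta|U_+|$ is forward invariant and the cone $|U_+|\le\eta|U_-|$ is backward invariant. The usual contraction argument then gives a unique line of solutions which decay exponentially along $p$. All the other solutions grow exponentially, which proves~(1). The decaying line depends holomorphically on holomorphic parameters, and it satisfies
\begin{equation}\label{close}
\delta u/(\tau_nu)=-\sqrt q+o(1)\quad\text{at }x .
\end{equation}
All this remains true for $e$ near $e_n$, and for paths uniformly $C^1$-close to $p$.

We now spread this line over a neighborhood of the level of $x$. Fix a projective embedding of $X$. At a point $y\in\overline{V_{2/3}}$, cut $X$ by the hyperplane through $y$ orthogonal to the leaf. Parametrize this transversal by the primitive of $s$ vanishing at $y$. We get points $\Phi_z(y)$, for small $z\in\C$, which are holomorphic in $z$ and smooth in $y$. The map $\Phi_z$ sends leaves to leaves and is $C^1$-close to the identity. So the paths $p_z=\Phi_z\circ p$ define decaying lines $\ell(z)$, holomorphic in $z$ and $e$, for $z$ in a disc independent of $n$.

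Suppose that $p_z$ and $p_{z'}$ lie on the same leaf. By (\ref{sameleaf}), $z-z'\in i\Lambda$, and $\Phi_z(y)$ and $\Phi_{z'}(y)$ lie on a common leaf for every $y$ in the level of $x$. Their leafwise distance is locally bounded in $y$, because a leafwise path between them can be deformed with $y$. The level is compact, so $p_z(t)$ and $p_{z'}(t)$ stay at bounded leafwise distance. Solutions are single-valued on the leaf, since $e\in\Omega_0$. Therefore a solution decaying along $p_z$ also decays along $p_{z'}$.

Thus the lines $\ell(z)$ are compatible with parallel transport. They extend to a horizontal holomorphic line subbundle of $E_e^*$ over a band $\{|\rho-\rho(x)|<\eta'\}$.

Two distinct horizontal line subbundles over a band are everywhere transverse. Indeed, the set where they meet is analytic and is a union of levels. There cannot be three of them, for then any two nonzero horizontal sections along a leaf would have comparable norms, whereas one decays and the others grow.

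Take $K$ large enough to meet every level in $\overline{V_{2/3}}$. The two branches of $\sqrt{\bf q}$ at a point of $K$ give two line subbundles, which are distinct by (\ref{close}). Hence there are exactly two over each small band, and they glue into two line subbundles $\ell^\pm$ over $V_{2/3}$.

In a flow box adapted to $\Delta$, choose a solution in $\ell^\pm$ by its initial data on a transversal contained in $\partial\D\times\D$. The function $hu$ is holomorphic in $e$ on $\partial\D\times\D$, and so inside the box by Cauchy's formula. This proves~(2).

By (\ref{close}), at each point of $K$ the two forms $\alpha_n^\pm/\tau_n$ are close to the two values of $\sqrt{\bf q}$. Let $K$ exhaust $V_{1/2}\setminus\Delta$ and pass to a subsequence. Then $\alpha_n^+/\tau_n$ converges to a single-valued square root of ${\bf q}$ on $V_{1/2}\setminus\Delta$. If $q$ were not a square in $\C(X)$, the extension $\C(X)(\sqrt q)$ would define a double cover trivial over $V_{1/2}$. Its branch curve would miss $V$, so it would be trivial over $V$, contrary to Lemma~\ref{cover}. Therefore ${\bf q}=\gamma^2$ with $\gamma\in H^0(X,K_\fol)$, and (3) follows.

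\medskip

\noindent {\it Step 4: the divisors.} We treat $D_n=D_n^+$. By (3), $D_n$ eventually avoids every compact subset of $V_{1/2}\setminus\Delta$. Let $\Delta'$ be an irreducible component of $\Delta$ meeting $V$. Remove from it the finitely many points where it is not smooth, is not transverse to $\fol$, or meets another component. For a remaining point $x\in V_{1/2}$, let $m_n(x)$ be the number of points of $D_n$ on the plaques of a small flow box around $x$. We show that, for large $n$, it takes the same value at any two such points $x,x'$.

The function $\psi=\alpha_n^+(\delta)$ satisfies $\psi^2=c_n+b_n\psi-\delta\psi$. On compact subsets of $X\setminus\Delta$, and for large $n$, define
$$
\psi_0=\tau_n\gamma(\delta),\qquad\psi_{j+1}=\sqrt{c_n+b_n\psi_j-\delta\psi_j},
$$
using the branch close to $\psi_0$. We have
$$
\psi-\psi_{j+1}=\frac{(b_n-\delta)(\psi-\psi_j)}{\psi+\psi_{j+1}} .
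$$
By Cauchy's estimates, $\psi-\psi_j=O(\tau_n^{1-j})$ on compact subsets of $V_{1/2}\setminus\Delta$.

Join $x$ to $x'$ by a path in the punctured curve $\Delta'$. This path may leave $V$. Consider the leafwise form which takes the value $\psi_j$ on $\delta$. Integrate it over small leafwise circles around $\Delta'$ and divide by $2\pi i$. We get a holomorphic function $R_j=O(\tau_n)$ on a fixed neighborhood of the path in $\Delta'$. If $k$ is the multiplicity of $\Delta'$ in $H$, then
$$
R_j=m_n(x)-k+O(\tau_n^{1-j})\quad\text{near }x,
$$
and similarly near $x'$. By the two-constants theorem there is $\theta>0$, depending only on the neighborhood, such that
$$
R_j=m_n(x)-k+O(\tau_n^{1-\theta j})\quad\text{near }x' .
$$
Taking $j>1/\theta$ gives $m_n(x)=m_n(x')$ for large $n$.

These integers are bounded by (\ref{degree}), so we may assume that they are equal to a constant $m_{\Delta'}$. In adapted flow boxes, the Weierstrass polynomials of $D_n$ then converge to those of $\sum m_{\Delta'}\Delta'$. This divisor has intersection $H\cdot T$ with $T$. Its components have bounded degree, so they lie in finitely many numerical classes, and each has positive intersection with $T$. Its degree is therefore bounded independently of the sequence.\qed

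\section{Holomorphic functions near infinity}

By Proposition~\ref{wkb} there is $\tau_0$ such that statements (1) and (2) hold at every point of
$$
\Omega_\infty=\{e\in\Omega_0:\tau(e)>\tau_0\}.
$$
The pairs $(e,\ell)$ form an unramified double covering $\widetilde\Omega_\infty$ of $\Omega_\infty$, over which $\ell$ is a holomorphic family of line bundles with connection. Transporting $\ell$ along a loop of $\widetilde\Omega_\infty$ gives a continuous automorphism of $\ell|_{V_{1/4}}$, well defined up to homotopy. We call its class in $H^1(V_{1/4},\Z)$ the {\it winding} of the loop.

\begin{lema}\label{winding}
If $\tau_0$ is large enough, the winding of every loop is the restriction of a class in $H^1(X,\Z)$.
\end{lema}

\pf If two divisors of $V_{1/2}$ are both close to a given one, their line bundles have uniformly close transition functions over $\overline{V_{1/4}}$. This gives a canonical homotopy class of isomorphisms between them, which we call {\it short}. Locally, short isomorphisms are compatible with composition and with transport along paths. The same notion makes sense for divisors on $X$.

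Let $\calp$ be the compact space of effective divisors on $X$ of degree at most $d_0$. We claim that if $C,C'\in\calp$ have sufficiently close restrictions to $V_{1/2}$, then the short isomorphism between $\calo(C)$ and $\calo(C')$ extends over $X\setminus\Gamma$.

Otherwise there are counterexamples $C_n\to C$ and $C_n'\to C'$ whose limits agree on $V_{1/2}$. The limits then agree off $\Gamma$. Composing the short isomorphisms $\calo(C_n)\to\calo(C)$ and $\calo(C')\to\calo(C_n')$ on $X$ gives the required extension, a contradiction.

By Proposition~\ref{wkb}(4), if $\tau_0$ is large then all the divisors $D(e,\ell)$ are uniformly close to restrictions of elements of $\calp$. Given a loop, subdivide it finely and choose such an element $C_j$ at each vertex. Up to conjugation, transport of $\calo(D)$ along the loop is the composition of the short isomorphisms $\calo(C_j)\to\calo(C_{j+1})$. It thus extends to an automorphism over $X\setminus\Gamma$. Since $\ell\simeq\calo(H-D)$, Lemma~\ref{sides}(c) finishes the proof.\qed

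\begin{prop}\label{functions}
There are holomorphic functions $G_1,\dots,G_m$ and a plurisubharmonic function $\Psi$ on $\Omega_\infty$ with the following properties. The values of the $G_k$ determine that of $\Psi$. The function $\Psi$ is smooth on a resolution, and $\Psi\to\infty$ as $\tau\to\infty$.
\end{prop}

\pf Let $\Theta$ be the real vector space of leafwise closed forms $\re\beta$, with $\beta\in H^0(X,K_\fol)$. The pairing
$$
\langle\vartheta,\vartheta'\rangle=\int\vartheta\wedge\vartheta'\wedge T
$$
is nondegenerate on $\Theta$, since $\langle\re\beta,\im\beta\rangle>0$ for $\beta\neq0$. Restricting harmonic forms to the leaves gives a map $H^1(X,\R)\to\Theta$. It is injective because no holomorphic $1$-form defines $\fol$. So the image of $H^1(X,\Z)$ is discrete, and $\Theta$ has a basis $(\vartheta_j)$ which pairs integrally with it.

For $(e,\ell)\in\widetilde\Omega_\infty$, choose a smooth Hermitian metric on $\ell$. The form $\dF\log\|\phi\|$ does not depend on the local horizontal frame $\phi$. Put
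$$
\chi_j(e,\ell)=\langle\dF\log\|\phi\|,\vartheta_j\rangle .
$$
By Stokes' formula this does not depend on the metric.

Near a point $(e_0,\ell_0)$, a partition of unity gives smooth isomorphisms $\ell_0\to\ell$ over $V_{1/4}$ which depend holomorphically on $e$. The difference between the two flat leafwise connections is then a leafwise closed complex $1$-form $\eta_e$, holomorphic in $e$. With the appropriate sign, $\langle\eta_e,\vartheta_j\rangle$ is a holomorphic function with real part $\chi_j(e,\ell)-\chi_j(e_0,\ell_0)$.

Continuation along a loop of winding $\nu$ changes this function by $\pm2\pi i\langle\nu,\vartheta_j\rangle$. By Lemma~\ref{winding} this number lies in $2\pi i\Z$. Hence $\chi_j=\log|F_j|$ for a nowhere vanishing holomorphic function $F_j$ on $\widetilde\Omega_\infty$.

Let $F_j^\pm$ be the two values of $F_j$ over $e$. Take for the $G_k$ the functions $F_j^++F_j^-$ and $F_j^+F_j^-$, and put
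$$
\Psi=\sum_j\Big[(\log|F_j^+|)^2+(\log|F_j^-|)^2\Big].
$$

It remains to check that $\Psi\to\infty$. Take a sequence as in Proposition~\ref{wkb}. In adapted flow boxes, let $g_n$ be convergent local equations of $D_n^+$. The holomorphic forms
$$
\big(\alpha_n^+-\dF\log(g_n/h)\big)/\tau_n
$$
tend to $\gamma$ on $\partial\D\times\D$, and therefore in the whole box. The frames of $\ell_n^+\simeq\calo(H-D_n^+)$ defined by $g_n/h$ have convergent transition functions. So we can choose metrics whose weights in these frames are bounded in $C^1$. Then $\dF\log\|\phi\|=\tau_n\re\gamma+o(\tau_n)$, and
$$
\chi_j(e_n,\ell_n^+)/\tau_n\to\langle\re\gamma,\vartheta_j\rangle .
$$
These limits are not all zero.\qed

\section{Invariant currents and Herman rings}

We now drop the standing assumptions of Section~2.2. The construction of the vector field $\xi$ below is that of Ghys, G\'omez-Mont and Saludes \cite{ggs}, which in turn adapts Sullivan's argument on wandering domains.

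\begin{prop}\label{two}
Let $T_1,T_2$ be non-proportional diffuse invariant currents whose supports avoid the singular set. Then $\fol$ has a Herman ring, or a compact leaf free of singular points.
\end{prop}

\pf {\it Step 1: an invariant function.} Each $T_i$ has local potentials which are constant along plaques, and we take them equal to zero off the support. Patching them by a partition of unity gives a smooth representative of the class of $T_i$ whose restriction to the leaves is $\dF$-exact. So $T_i\cdot T_j=0$ for all $i,j$, as in \cite{touzet}. After scaling we therefore have $T_1-T_2=dd^cu$, with $u\in W^{1,1}$ nonconstant.

In a flow box with transverse coordinate $z$, write $u=\varphi(z)+\re\Phi$. Here $\Phi$ is holomorphic, and $\varphi$ is a difference of subharmonic functions whose Laplacians have no atoms. Off the supports $u$ is pluriharmonic. So the leafwise $(1,0)$-derivative of $u$ is a section $\beta\in H^0(X,K_\fol)$.

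Cover the support of $T_1$ by finitely many flow boxes. In each box, regularize $\varphi$ by convolution at scale $\epsilon$. Patch the resulting functions into a smooth function $u_\epsilon$. The mean oscillation of $\varphi$ on a disc of radius $\epsilon$ about $z_0$ is at most
$$
C\int\min\Big(1,\frac{\epsilon}{|z-z_0|}\Big)\,|\Delta\varphi|+O(\epsilon).
$$
This tends to zero uniformly, because there are no atoms. So on overlaps the regularizations differ by $o(1)$, and $\dF u_\epsilon\to\beta+\bar\beta$ uniformly. Stokes' formula gives $\int\beta\wedge\bar\beta\wedge T_1=0$. Thus $\beta$ vanishes on the support of $T_1$, which is Zariski dense, and $\beta=0$. In other words, $u$ is a holonomy invariant function of $z$.

\medskip

\noindent {\it Step 2: an invariant vector field.} The function $u$ is continuous near the singular points, and $du=0$ almost everywhere on each of its level sets. So there is a compact interval $I$, containing no value of $u$ at a singular point, such that the transverse measure
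$$
\mu={\bf 1}_{\{u\in I\}}\,i\,\partial u\wedge\bar\partial u
$$
is nonzero. This measure is invariant, and its support $K$ avoids the singular set. It is locally finite, as one sees by testing the measure $\Delta u$ against a truncation of $u$.

For a bounded Borel function $\theta$ supported in $I$, consider
$$
\nu_\theta=\theta(u)\,\frac{u_{\bar z}}{u_z}\;d\bar z\otimes\frac{\partial}{\partial z},
$$
set equal to zero where $u_z=0$. This is a bounded $\bar\partial$-closed $(0,1)$-form on $X$ with values in $N$. The distribution of $u$ under $\mu$ has no atoms, so these forms span an infinite-dimensional space.

On a subspace of finite codimension we can solve $\bar\partial\xi=\nu_\theta$, linearly in $\nu_\theta$. In a flow box, $\xi$ is the sum of a holomorphic section and the Cauchy transform of a bounded function of $z$. Hence $\nabla\xi$ lies in the finite-dimensional space $H^0(X,N\otimes K_\fol)$. So there is a choice with $\nu_\theta\neq0$ and $\nabla\xi=0$.

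Then $\xi=\xi(z)\,\partial/\partial z$ is invariant by holonomy and has modulus of continuity $Cr\log(1/r)$. Since $\bar\partial\xi=0$ almost everywhere on $\{\xi=0\}$, there is a point $x_0\in K$ with $\xi(x_0)\neq0$. Let $L$ be its leaf.

\medskip

\noindent {\it Step 3: the ring.} Give the transversals the invariant metric $|dz|/|\xi|$, defined where $\xi\ne0$. By the modulus of continuity, the zeros of $\xi$ are at infinite distance. Since $\xi$ is bounded, balls of small radius have uniformly small Euclidean diameter. Use a finite foliated atlas near $K$. By induction on the number of changes of chart, there is $\epsilon>0$ such that every holonomy map along $L$ is defined on a ball of radius $\epsilon$, and sends it isometrically onto another one. The same then holds, with radius $\epsilon/2$, for the leaves passing near $x_0$.

The balls of a given small radius centered on $L$ all have the same positive $\mu$-measure, and $\mu$ is finite. So $L$ meets the transversals in a totally bounded set. Consequently, if $\epsilon''<\epsilon'$ are small, the saturation of the ball $B(x_0,\epsilon'')$ is relatively compact in that of $B(x_0,\epsilon')$.

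Consider the holonomy maps sending a point near $x_0$ to a point near $x_0$. They form a normal family on $B(x_0,\epsilon/4)$. Their closure $G$ is a locally compact local group of holomorphic maps preserving $\xi$ and $u$. An element of $G$ which fixes a point has derivative $1$ there and preserves a bounded neighborhood, so it is the identity. Hence the elements moving a point near $x_0$ only slightly are close to the identity. By H.~Cartan's theorem \cite{cartan}, $G$ is a local Lie group, and its dimension is at most two because it acts freely.

If the dimension is two, $u$ is constant near $x_0$, which contradicts $x_0\in K$. If it is zero, $L$ does not accumulate on itself, and by total boundedness $L$ is compact.

If it is one, there is a coordinate $z$ centered at $x_0$ in which $G$ acts by $z\mapsto z+it$, with $t\in\R$. Then $dz$ extends by holonomy to a closed holomorphic form $s$ on the saturation $V$ of a small square centered at $x_0$. Likewise $\re z$ extends to a function $\rho$ on $V$. The translations given by holonomy are dense in $G$. Together with the relative compactness noted above, this shows that $\rho$ is proper onto an open interval. After scaling, $V$ is a Herman ring.\qed

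\section{Proofs of the main results}

We need the following theorem of Grauert and Riemenschneider \cite{gr}; see also \cite{nr}. Let $U$ be a relatively compact domain in a K\"ahler manifold, with non-empty smooth weakly pseudoconvex boundary. If $G$ is holomorphic near $\partial U$, then the harmonic function on $U$ with boundary values $G$ is pluriharmonic.

\medskip

\noindent {\it Proof of Theorem A}. Suppose that neither (i) nor (ii) holds, so that Sections~2.2 to~5 apply. By (\ref{bounded}) and Proposition~\ref{wkb}(1), we have $\tau(f(w))\le\tau_0$ for $w$ outside a discrete set. Hence $f$ is an entire curve in the compact set $\Omega_0\cap\{\tau\le\tau_0\}$.

For $r>\tau_0$, let $Z_r$ be the smallest closed analytic subset of $\Omega_0\cap\{\tau<r\}$ containing $f(\C)$. It is irreducible. Its dimension is nondecreasing in $r$, so it is equal to a constant $d$ for $r\ge r_0$.

Choose $R_0$ larger than the values of $\Psi$ on $\{r_0\le\tau\le r_0+1\}$. Then choose $r>r_0+2$ such that $\Psi>R_0+1$ on $\{\tau\ge r-1\}$. Let $\pi:\widetilde Z\to Z_r$ be a resolution by blow-ups. It is K\"ahler on relatively compact open sets. By minimality $f$ is not contained in a proper analytic subset of $Z_r$, so it lifts to an entire curve $\tilde f$ in $\widetilde Z$.

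Let $R\in(R_0,R_0+1)$ be a regular value of $\Psi$ on $\widetilde Z$. Let $U$ be the connected component containing $\tilde f(\C)$ of
$$
\{\tau<r_0+1\}\cup\{\tau>r_0,\ \Psi<R\}\subset\widetilde Z .
$$
It is relatively compact. Its boundary, if not empty, is a smooth weakly pseudoconvex hypersurface contained in $\{\Psi=R\}$. Moreover,
\begin{equation}\label{dense}
\text{$\tilde f(\C)$ is not contained in a proper analytic subset of $U$.}
\end{equation}
Indeed, by Remmert's theorem such a subset would project to a closed analytic subset of $\{\tau<r_0\}$ of dimension less than $d$ containing $f(\C)$.

\medskip

\noindent {\it First case: $\partial U$ is empty.} Then $U$ is a compact manifold. For each $j$, consider the pair
$$
\big(\sigma\wedge\delta^j\sigma,\ \delta\sigma\wedge\delta^j\sigma\big)/\omega
$$
as a function of $e$. By regularity, it takes values in a finite-dimensional space of pairs of rational functions on $X$. It is continuous, rational and homogeneous of degree one in $(P,Q)$. So it defines an element of
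$$
\big(H^0(U,\pi^*\calo(1))\otimes_\C\C(X)\big)^2 .
$$
This $\C(X)$-vector space is finite-dimensional and does not depend on $j$. Hence there is a nontrivial relation $\sum a_j\delta^j\sigma=0$, with $a_j\in\C(X)$, which holds in $\calm_e$ for every $e\in\pi(U)$.

All these modules are therefore quotients of a single differential module. By the Jordan--H\"older theorem, that module has only finitely many simple quotients up to isomorphism. This contradicts Lemma~\ref{simple}.

\medskip

\noindent {\it Second case: $\partial U$ is not empty.} Since $R$ is a regular value of $\Psi$, one of the functions $G_k$ is nonconstant near some component of $\partial U$. Its powers have linearly independent restrictions to $\partial U$. By the theorem of Grauert and Riemenschneider, we get an infinite-dimensional space of bounded pluriharmonic functions on $U$. By Liouville's theorem each of them is constant along $\tilde f$.

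Taking $\partial$ of their real and imaginary parts gives an infinite-dimensional space $\mathcal S$ of closed holomorphic $1$-forms on $U$ whose pull-backs by $\tilde f$ vanish. Choose a maximal family $\eta_1,\dots,\eta_p\in\mathcal S$ with $\eta_1\wedge\dots\wedge\eta_p\not\equiv0$. Any $\eta\in\mathcal S$ can be written as $\sum a_i\eta_i$ with $a_i$ meromorphic on $U$. Since all the forms are closed,
$$
da_i\wedge\eta_1\wedge\dots\wedge\eta_p=0 .
$$
By (\ref{dense}), the curve $\tilde f$ is contained neither in the poles of $a_i$ nor in the zeros of $\eta_1\wedge\dots\wedge\eta_p$. So $a_i$ is constant along $\tilde f$. By (\ref{dense}) again it is constant on $U$. Thus $\dim\mathcal S=p$, a contradiction.\qed

\noindent {\it Proof of Theorem B}. A compact leaf free of singular points has self-intersection zero, because its normal bundle is flat. The theorem therefore follows from Proposition~\ref{two} and Theorem~A.\qed

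\noindent {\it Proof of Corollary C}. We use the main theorem of \cite{dns}. For a foliation with hyperbolic singularities and no invariant curve, it says that directed positive $dd^c$-closed currents of mass one exist, and that either there is only one of them or all of them are closed.

Suppose that they are all closed. They are diffuse, since an atom would lie on an algebraic leaf \cite[Lemma 2.4]{rebelo}. Their supports avoid the singular points \cite[Lemma 4.2]{rebelo}. If there were two of them, Theorem~B would apply, and (i) is excluded by hypothesis. So (ii) would hold, with a holomorphic form $\eta$ on $X'$. Then $\pi_*(i\eta\wedge\bar\eta)$ would be a diffuse invariant current with full support. This is impossible at a hyperbolic singular point.\qed

\medskip

\centerline{\sc\large Examples}

\medskip

\noindent {\sc Example 1}. Both alternatives in Theorem~A occur. Let $L$ be a unitary flat line bundle of infinite order on a curve. On ${\mathbb P}(\calo\oplus L)$, the form $dz/z$ in flat fiber coordinates defines a foliation with Herman rings. The two invariant sections have self-intersection zero.

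Next let $A$ be a simple abelian surface, and let $s\ne0$ be a holomorphic $1$-form whose real part has integral periods. The linear foliation defined by $s$ descends to the Kummer surface of $A$, where it has Herman rings. Its only invariant curves are the sixteen disjoint $(-2)$-curves, so (i) fails. The Kummer surface has no holomorphic $1$-form, so the cover in (ii) cannot be dispensed with.

\medskip

\noindent {\sc Example 2}. Let $S$ be a compact connected real analytic hypersurface which is invariant by a foliation $\fol$ of a projective surface and contains no singular point. Suppose that the foliation induced on $S$ is defined by a closed real analytic $1$-form without zeros. Complexifying this form in the transverse coordinate gives a Herman ring around $S$. Hence, if $\fol$ has no algebraic leaf, it is defined by a holomorphic $1$-form on a generically finite cover. This holds whatever the periods of the form and whatever the singularities of $\fol$ away from $S$.

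\end{document}
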